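\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[top=3.2cm, bottom=3.2cm, left=3.4cm, right=3.4cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\lK}{\mathbb{K}}
\newcommand{\lL}{\mathbb{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\hot}{\mathbin{\hat\otimes}}
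\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dom}{dom}

\begin{document}
\title[$K$-amenability implies the Baum--Connes conjecture]{$K$-amenability implies the Baum--Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $K$-amenable second countable locally compact group satisfies the Baum--Connes conjecture with coefficients. In fact, $K$-amenability is equivalent to the existence of a $\gamma$-element equal to $1$. For an arbitrary group, the assembly map becomes bijective once a tempered element of Kasparov's representation ring is inverted. The proofs extract a proper $\Cs$-algebra from the high tensor powers of one Fredholm module.
\end{abstract}
\maketitle

\section{Introduction}
\renewcommand{\thetheorem}{\Alph{theorem}}

Cuntz \cite{Cuntz} called a countable group $\Gamma$ \emph{$K$-amenable} if the quotient map $\Cs(\Gamma)\to\Cs_\red(\Gamma)$ is invertible in $KK$-theory. This notion divides the computation of $K_*(\Cs_\red(\Gamma))$ into two tasks:
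\begin{itemize}
\item[(1)] to show that $\Gamma$ is $K$-amenable;
\item[(2)] to determine $K_*(\Cs(\Gamma))$.
\end{itemize}
Julg and Valette \cite{JV} extended the definition to locally compact groups and carried out (1) for actions on trees with amenable stabilizers. Pimsner \cite{Pimsner} allowed $K$-amenable stabilizers. For amalgamated free products of $\Cs$-algebras with conditional expectations, the analogue of (1) is due to Hasegawa \cite{Hasegawa} and to Fima and Germain \cite{FG}, and that of (2) to Thomsen \cite{Thomsen} and again \cite{FG}. Hasegawa's paper, which derives (1) from a single Fredholm module, was the starting point of this work.

\medskip
For a $K$-amenable group, the expected answer to (2) is the left-hand side of the Baum--Connes conjecture \cite{BCH}. Kasparov's Dirac--dual Dirac method \cite{Kasparov} performs both tasks at once whenever it factors the unit of the ring $R(G)=KK^G(\C,\C)$ through a proper algebra; one then says that $\gamma=1$. Higson and Kasparov \cite{HK} found such a factorization for groups with the Haagerup property; see also Tu \cite{Tu}. There the proper algebra is built from a space on which the group acts. The definition of $K$-amenability provides no such space. We prove that it provides the factorization nevertheless, so that for groups (2) is a consequence of (1).

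\begin{theorem}\label{thmA}
For a second countable locally compact group $G$, the following are equivalent.
\begin{itemize}
\item[(i)] $G$ is $K$-amenable.
\item[(ii)] There are a separable nuclear proper $G$-$\Cs$-algebra $\cP$ and elements $\eta\in KK^G(\C,\cP)$ and $d\in KK^G(\cP,\C)$ such that $\eta\otimes_\cP d=1$ in $R(G)$.
\end{itemize}
In particular, the full and the reduced Baum--Connes assembly maps of a $K$-amenable group are bijective for all separable coefficients.
\end{theorem}

The implication from (ii) to (i) is known \cite{Tu}. The new part is the converse.

\begin{corollary}\label{corB}
Let $\Gamma$ be a countable $K$-amenable group. Then $\Cs(\Gamma)$ and $\Cs_\red(\Gamma)$ satisfy the universal coefficient theorem \textup{(UCT)}, and $\Gamma$ satisfies the Novikov conjecture. If $\Gamma$ is torsion-free, the only projections in $\Cs_\red(\Gamma)$ are $0$ and $1$. Moreover, the class of countable $K$-amenable groups is closed under extensions.
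\end{corollary}

The method also applies to groups that are not $K$-amenable. Recall that both sides of the assembly map are modules over $R(G)$.

\begin{theorem}\label{thmC}
Let $G$ be a second countable locally compact group and $A$ a separable $G$-$\Cs$-algebra. Let $x\in R(G)$ be carried by a representation that is weakly contained in a mixing one, for instance by a tempered representation. Then every element of the kernel and of the cokernel of the \textup(full or reduced\textup) assembly map for $A$ is annihilated by a power of $x$. If $x$ restricts to an invertible element on every compact subgroup, the assembly map is split injective.
\end{theorem}

If $G$ has the Haagerup property, we may take $x=1$. This gives a short new proof of the Baum--Connes conjecture for these groups, without infinite-dimensional Bott periodicity. For a torsion-free countable group $\Gamma$, split injectivity follows from the existence of one class in $K^0(\Cs_\red(\Gamma))$ whose pairing with the unit is $1$. The closest earlier result we know is Nishikawa's direct splitting method \cite{Nishikawa}. It also starts from a single cycle for $R(G)$, but requires the operator to satisfy locality conditions over a proper $G$-space. Theorem \ref{thmC} imposes no such condition on the operator.

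A variant of Theorem \ref{thmC} applies to Skandalis's $K$-nuclearity \cite{Skandalis}.

\begin{corollary}\label{corD}
Let $\Gamma$ be a countable torsion-free group such that $\Cs_\red(\Gamma)$ is $K$-nuclear; this holds if $\Cs_\red(\Gamma)$ satisfies the \textup{UCT}. Then $K_*(B\Gamma)\to K_*(\Cs_\red(\Gamma))$ is rationally injective. If $\Gamma$ also embeds coarsely into a Hilbert space, the only projections in $\Cs_\red(\Gamma)$ are $0$ and $1$.
\end{corollary}

The Baum--Connes conjecture fails in general with coefficients \cite{HLS}. According to the recent preprints \cite{OpenAI}, both conclusions of Corollary \ref{corD} also fail for some torsion-free groups. Our results are general implications: we do not prove surjectivity of the assembly map for any group with property (T) for which it was open.

\medskip
The idea of the proof is as follows. Represent $x$ by an unbounded Fredholm module $(H,D)$. Then $x^n$ is represented on $H^{\hot n}$ by
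\[
\wt D_n=n^{-1/2}\bigl(D^{(1)}+\dots+D^{(n)}\bigr).
\]
Odd operators on different factors anticommute, so $g(\wt D_n)-\wt D_n$ is bounded uniformly in $n$. On the other hand, the averages $\frac1n\sum_j c^{(j)}$ of even operators become central as $n\to\infty$. The limit algebra is therefore fibred over a space of positive functionals. Compactness of the resolvent of $D$ prevents any loss of mass, and $G$ acts properly on the normal states of a mixing representation.

Several ingredients are borrowed. The asymptotic centrality of averages is familiar from mean field theory \cite{RW}, and the Clifford algebras in the limit are those of Hudson's fermionic central limit theorem \cite{Hudson}. Our proper space is modelled on the one of Kasparov and Skandalis \cite{KS}. Obtaining a Dirac element from an extension with contractible ideal is an idea of \cite{HK}.

\medskip
Throughout, $G$ is a second countable locally compact group with a left Haar measure, and $G_1\subset G_2\subset\cdots$ are compact sets whose interiors cover $G$. A \emph{$G$-algebra} is a separable, trivially graded $\Cs$-algebra with a continuous action of $G$. We write $\otimes$ for the minimal and $\hot$ for the graded exterior tensor product, $\lK(X)\subset\lL(X)$ for the compact and the adjointable operators on a Hilbert module, and $[S]$ for the closed span of $S$. We put $[a,b]=ab-ba$ and $\{a,b\}=ab+ba$ regardless of degrees.

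\section{Preliminaries}
\setcounter{theorem}{0}\renewcommand{\thetheorem}{\arabic{section}.\arabic{theorem}}

\subsection{Representations and proper algebras}\label{ss-proper}
Representations of $G$ are unitary, strongly continuous, and act on separable Hilbert spaces. A representation is \emph{tempered} if it is weakly contained in the regular one, and \emph{mixing} if its matrix coefficients vanish at infinity. The regular representation is mixing. The group has the \emph{Haagerup property} if the trivial representation is weakly contained in a mixing one. An operator $V$ between $G$-Hilbert modules is \emph{$G$-continuous} if $g\mapsto g(V)$ is norm continuous.

We need a form of Voiculescu's theorem. The proof is Arveson's \cite{Arveson}; we include it because $G$ need not be discrete.

\begin{lemma}\label{lem-V}
If $\pi$ is weakly contained in $\sigma$, there is a $G$-continuous isometry $V:H_\pi\to H_\sigma\otimes\ell^2$ such that $g(V)-V$ is compact for every $g\in G$.
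\end{lemma}
\begin{proof}
Put $\sigma'=\sigma\otimes1_{\ell^2}$. A quasi-invariant approximate unit \cite[Lemma 1.4]{Kasparov} gives positive finite rank operators $f_k$ on $H_\pi$ with $\sum_kf_k^2=1$ and $\|[\pi(g),f_k]\|\le2^{-k}$ for $g\in G_k$. Let $p_k$ be the range projection of $f_k$. By weak containment, there is an isometry $V_k:p_kH_\pi\to H_\sigma\otimes\ell^2$ with $\|V_k^*\sigma'(g)V_k-p_k\pi(g)p_k\|\le2^{-k}$ for $g\in G_k$. Define $V\xi=(V_kf_k\xi)_k$, and identify $\bigoplus_k\sigma'$ with $\sigma'$. Then $V$ is an isometry, and
\[
\kappa(g):=V^*\sigma'(g)V-\pi(g)=\sum_kf_k\bigl(V_k^*\sigma'(g)V_k-\pi(g)\bigr)f_k+\sum_kf_k[\pi(g),f_k].
\]
The series converge in norm, uniformly on compact sets. So $\kappa$ is norm continuous with compact values, and it vanishes at the unit. The lemma now follows from
\begin{equation}\label{eq-V}
|\sigma'(g)V-V\pi(g)|^2=-\kappa(g)^*\pi(g)-\pi(g)^*\kappa(g).\qedhere
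\end{equation}
\end{proof}

A $G$-algebra $P$ is \emph{proper} if there are a second countable locally compact proper $G$-space $Y$ and an equivariant $*$-homomorphism from $C_0(Y)$ to the centre of $M(P)$ with $[C_0(Y)P]=P$. On such a space there are bounded continuous functions $k\ge0$ and $0\le\chi\le1$ with
\begin{equation}\label{eq-cutoff}
\int_Gk(g^{-1}y)^2\,dg=1\quad(y\in Y),\qquad\chi k=k,
\end{equation}
such that the support of $\chi$ meets every $G$-compact set in a compact set. Here $k^2$ is a usual cut-off function, made bounded by convolution with an element of $C_c(G)$.

For a $G$-algebra $\cC$, let $Q(\cC)$ be the set of positive functionals of norm at most $1$. It is a compact metrizable $G$-space in the weak$^*$ topology. Each $c\in\cC$ defines the function $\hat c(\rho)=\rho(c)$ on it.

\begin{lemma}[{cf.~\cite{KS}}]\label{lem-Y}
Suppose that $\|c\,g(c')\|\to0$ as $g\to\infty$ for all $c,c'\in\cC$. Then $G$ acts properly on the open set $Y(\cC)=\{\rho\in Q(\cC):\|\rho\|>1/2\}$.
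\end{lemma}
\begin{proof}
The set $Y(\cC)$ is the increasing union of the open sets $\{\hat e>1/2\}$, where $e$ runs through an increasing approximate unit. So a compact subset $L$ lies in $\{\hat e\ge1/2+\delta\}$ for some positive contraction $e$ and some $\delta>0$. If $gL$ meets $L$, then
\[
1+2\delta\le\|e+g(e)\|\le1+\|e^{1/2}g(e^{1/2})\|.
\]
This confines $g$ to a compact set.
\end{proof}

The hypothesis holds for $C_0(G)$, and for the compact operators on a mixing representation.

\subsection{Equivariant $KK$-theory}
Our reference is \cite{Kasparov}. A \emph{cycle} over a $G$-algebra $E$ is a countably generated graded $G$-Hilbert $E$-module $X$, together with an odd self-adjoint $G$-continuous $F\in\lL(X)$ such that $1-F^2$ and all $g(F)-F$ are compact. A homotopy is a cycle over $E\otimes C[0,1]$. The homotopy classes form $KK^G(\C,E)$, and we say that the class of $(X,F)$ is \emph{carried by} $X$.

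\begin{definition}[\cite{JV}]
The group $G$ is \emph{$K$-amenable} if $1\in R(G)$ is carried by a tempered representation.
\end{definition}

For countable groups this agrees with the definition in the introduction \cite[Theorem 2.1]{Cuntz}. The property passes to closed subgroups.

\begin{lemma}\label{lem-move}
Let $x\in KK^G(\C,E)$ be carried by $X$, and let $Z=X\otimes\ell^2$ with the grading forgotten. Let $W$ be a countably generated $G$-Hilbert $E$-module and $V\in\lL(Z,W)$ a $G$-continuous isometry such that all $g(V)-V$ are compact. Then $x$ is carried by the module with even part $W$ and odd part $W$.
\end{lemma}
\begin{proof}
After adding a degenerate cycle, both the even and the odd part of our module are isomorphic to $Z$. The cycle is then given by a $G$-continuous $S\in\lL(Z)$ that is unitary and invariant modulo compact operators. The unitaries $U_s=\exp\bigl(s\left[\begin{smallmatrix}0&-V^*\\V&0\end{smallmatrix}\right]\bigr)$ on $Z\oplus W$ are $G$-continuous and invariant modulo compact operators. For $0\le s\le\pi/2$, the path $U_s(S\oplus1)U_s^*$ joins $S\oplus1$ to $1\oplus(1+V(S-1)V^*)$. The summands $1$ give degenerate cycles.
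\end{proof}

An \emph{unbounded cycle} $(X,D)$ consists of a module $X$ as above and an odd self-adjoint regular operator $D$ with compact resolvent and invariant domain. We require that $g\mapsto g(D)-D$ be a norm continuous map into $\lK(X)$. Then $(X,\frac2\pi\arctan D)$ is a cycle, as one sees from the strongly convergent integral
\begin{equation}\label{eq-arctan}
\frac2\pi\arctan D=\frac1\pi\int_1^\infty\bigl((D+i\lambda)^{-1}+(D-i\lambda)^{-1}\bigr)\,d\lambda.
\end{equation}
Its class does not change when $D$ is multiplied by a positive number. For two unbounded cycles, $D\hot1+1\hot D'$ is self-adjoint and regular, has compact resolvent, and represents the exterior product \cite{BJ}. The next lemma is an equivariant version of another result of Baaj and Julg \cite{BJ}.

\begin{lemma}\label{lem-unbounded}
For every cycle $(X,F)$ there is an unbounded cycle $(X,D)$ such that $\frac2\pi\arctan D-F$ is compact.
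\end{lemma}
\begin{proof}
By \cite[Lemma 1.4]{Kasparov}, there is an approximate unit $(e_k)$ of $\lK(X)$ with the following properties. It consists of functions of one even strictly positive element, it satisfies $e_{k+1}e_k=e_k$, and for $g\in G_k$ the operators
\[
[e_k,F],\qquad g(e_k)-e_k,\qquad(1-F^2)(1-e_k),\qquad(g(F)-F)(1-e_k)
\]
have norm at most $2^{-k}$. Then $N=\sum_k(1-e_k)$ is a positive regular operator with compact resolvent, whose domain is preserved by $F$ and $G$. The operators $[N,F]$, $g(N)-N$, $(1-F^2)N$ and $(g(F)-F)N$ extend to compact operators that depend continuously on $g$. Hence $D=\frac12(FN+NF)$ is odd and symmetric on $\dom N$, and $g(D)-D$ is compact and continuous in $g$.

For real $\lambda$ with $|\lambda|\ge1$, put $S_\lambda=(FN-i\lambda)(N^2+\lambda^2)^{-1}$. This compact operator has norm $O(|\lambda|^{-1})$ and range in $\dom N$. Since $D-FN$ is bounded and $FNFN-N^2$ is a bounded operator times $N$, we have $(D+i\lambda)S_\lambda=1+O(|\lambda|^{-1})$. So $D+i\lambda$ is surjective for large $|\lambda|$. Therefore $D$ is self-adjoint and regular, and $(D+i\lambda)^{-1}=S_\lambda+O(\lambda^{-2})$ is compact. By \eqref{eq-arctan}, the operator $\frac2\pi\arctan D$ is a compact perturbation of $F\cdot\frac2\pi\arctan N$, hence of $F$.
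\end{proof}

\subsection{The assembly map}
The symbol $\rtimes$ denotes either the full or the reduced crossed product, and $\mu:\Ktop_*(G;A)\to K_*(A\rtimes G)$ is the corresponding assembly map \cite{BCH}. We use the following standard facts.
\begin{itemize}
\item[(F1)] Both sides are functors on $KK^G$ that commute with countable direct sums, and $\mu$ is natural. Every extension of $G$-algebras gives a six-term exact sequence in $\Ktop_*$ \cite{CE,KS,MN}.
\item[(F2)] If $A$ is proper, its full and reduced crossed products coincide and $\mu$ is bijective \cite{CEM,MN}.
\item[(F3)] An element of $KK^G(A,A')$ that is invertible over every compact subgroup induces an isomorphism on $\Ktop_*$ \cite{MN}.
\item[(F4)] Suppose that an extension of $G$-algebras has an equivariant completely positive contractive section and that its ideal is zero in $KK^G$. Then the quotient map is invertible in $KK^G$ \cite[Section 2]{MN}.
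\end{itemize}
We write $x\cdot y$ for the action of $x\in KK^G(\C,E)$ on an element $y$ of either side. It changes the coefficients from $A$ to $A\otimes E$.

\section{Proof}

\subsection{The limit of the tensor powers}\label{ss-limit}
For a homogeneous operator $a$ on the $j$-th factor of a graded tensor product, let $a^{(j)}=1\hot\cdots\hot a\hot\cdots\hot1$. Operators on different factors anticommute if both are odd, and commute otherwise.

\begin{lemma}\label{lem-est}
Let $D_j$ be an odd self-adjoint operator on a graded Hilbert space $H_j$ for $1\le j\le m$. For $t>0$, put $\wt D=t^{-1/2}\sum_jD_j^{(j)}$ and $r=(\wt D+i)^{-1}$.
\begin{itemize}
\item[(i)] If the $b_j$ are odd self-adjoint contractions, then $\|\sum_jb_j^{(j)}\|\le\sqrt m$.
\item[(ii)] If the $c_j$ are even and the $a_j$ are homogeneous contractions, then $c=\sum_jc_j^{(j)}$ satisfies $\|[c,\sum_ja_j^{(j)}]\|\le2m$ and $\|[c,r]\|\le2\sqrt m$.
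\item[(iii)] Let the numbers $p_j\in[0,2/t]$ have sum $1$. If the $c_j$ are even bounded operators with $0\le c_j\le\delta(1+D_j^2)$ as forms, then $r^*\bigl(\sum_jp_jc_j^{(j)}\bigr)r\le2\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
By anticommutation, $(\sum_jb_j^{(j)})^2=\sum_j(b_j^2)^{(j)}$, which gives (i). In the same way, $\dom\wt D=\bigcap_j\dom D_j^{(j)}$ and
\begin{equation}\label{eq-energy}
\sum_j\|D_j^{(j)}\zeta\|^2=t\,\|\wt D\zeta\|^2.
\end{equation}
In (iii) we thus have $\sum_jp_jc_j^{(j)}\le\delta(1+2\wt D^2)$, and the claim follows.

The first commutator in (ii) is $\sum_j[c_j,a_j]^{(j)}$. For the second, take unit vectors $\xi,\xi'$ and put $\zeta=r^*\xi$ and $\zeta'=r\xi'$. The vectors $\zeta,\zeta',\wt D\zeta,\wt D\zeta'$ have norm at most $1$. Terms involving two different factors cancel, so
\begin{align*}
\langle\xi,[c,r]\xi'\rangle&=\langle\wt D\zeta,c\zeta'\rangle-\langle c^*\zeta,\wt D\zeta'\rangle\\
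&=t^{-1/2}\sum_j\Bigl(\langle D_j^{(j)}\zeta,c_j^{(j)}\zeta'\rangle-\langle c_j^{(j)*}\zeta,D_j^{(j)}\zeta'\rangle\Bigr).
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{eq-energy}, this has modulus at most $2\sqrt m$.
\end{proof}

We now fix the following data:
\begin{itemize}
\item a unital separable $\Cs$-algebra $E$ with the trivial action;
\item a graded representation $H$ and an unbounded cycle $(X,D)$ over $E$ with $X=H\otimes E$, whose class is denoted by $x$;
\item a separable invariant $\Cs$-algebra $\cC$ of even operators on $H$, with $[\cC H]=H$, on which $G$ acts continuously.
\end{itemize}
We let $\cC$ act on $X$ through $H$. For Theorems \ref{thmA} and \ref{thmC} only $E=\C$ is needed. We assemble the tensor powers of $X$ into one module $\cE$ over a parameter space $T$, in two ways.

\medskip
\emph{The discrete case.} Let $T=\{2,3,\dots\}$, and let $\cE=\bigoplus_{n\in T}X^{\hot n}$, a Hilbert module over $\bigoplus_nE^{\otimes n}$. Let $\cV$ be the space of odd self-adjoint elements of $\lK(X)$. For $b\in\cV$ and $t=n\in T$, put
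\[
\wt D_t=t^{-1/2}\sum_{j=1}^nD^{(j)},\qquad\wt b_t=t^{-1/2}\sum_{j=1}^nb^{(j)}.
\]

\emph{The continuous case.} Here $E=\C$, and we are also given an unbounded cycle $(X',D')$ over $C[0,1]$ whose fibres $(X'_s,D'_s)$ at $s=0$ and $s=1$ are the unit cycle $(\C,0)$ and $(H,D)$. Thus $x=1$. Let $T=[2,\infty)$. Over $[n,n+1]$ take the module $H^{\hot n}\hot X'$, whose fibre at $t=n+s$ is $H^{\hot n}\hot X'_s$. These modules match at the integers and form a countably generated $G$-Hilbert $C_0(T)$-module $\cE$. Each $D'_s$ has index $1$, so all fibres are nonzero and $\cE$ is full. Let $\cV$ be the space of odd self-adjoint elements $b=(b_s)$ of $\lK(X')$, and put
\[
\wt D_t=t^{-1/2}\Bigl(\sum_{j=1}^nD^{(j)}+(D'_s)^{(n+1)}\Bigr),\qquad
\wt b_t=t^{-1/2}\Bigl(\sum_{j=1}^nb_1^{(j)}+b_s^{(n+1)}\Bigr).
\]
These formulas match at the integers, because odd operators on $X'_0=\C$ vanish.

\medskip
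The rest of this subsection applies to both cases. For an even $c\in\lL(X)$ and $t=n+s\in T$ (with $s=0$ in the discrete case), define the average
\[
\overline c_t=\frac1{t-1}\Bigl(\sum_{j=1}^{n-1}c^{(j)}+s\,c^{(n)}\Bigr).
\]
This too matches at the integers. The weights are at most $2/t$ and have sum $1$. There are at most $t+1$ tensor factors over $t$, and Lemma \ref{lem-est} applies to them once $E$ is faithfully represented on a Hilbert space. In particular $\|\wt b_t\|\le2\|b\|$. So $\wt b$, $\overline c$ and
\[
r=(\wt D+i)^{-1}=u-iw,\qquad u=\wt D(1+\wt D^2)^{-1},\qquad w=(1+\wt D^2)^{-1}
\]
are elements of $\lL(\cE)$. The operator $r$ has dense range, and it is compact over every compact subset of $T$. Let $\varepsilon$ be the grading operator of $\cE$.

\begin{definition}
Put $\cI=\lK(\cE)$. Let $\cM\subset\lL(\cE)$ be the $\Cs$-algebra generated by $\cI$, $\varepsilon$, $r$, the $\wt b$ with $b\in\cV$, and the $\overline c$ with $c\in\cC$. Let $\cB$ be the closed ideal of $\cM$ generated by $\cI$ and $r$, and let $\cP=\cB/\cI$.
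\end{definition}

We regard all these algebras as trivially graded. They are separable. With $b_g=g(D)-D$ in the discrete case and $b_g=g(D')-D'$ in the continuous one, we have
\begin{equation}\label{eq-gD}
g(\wt D)=\wt D+\wt{b_g},\qquad g(r)=r(1+\wt{b_g}\,r)^{-1},\qquad\|g(r)-r\|\le2\|b_g\|.
\end{equation}
The maps $b\mapsto\wt b$ and $c\mapsto\overline c$ are bounded and equivariant. Hence $\cM$, $\cB$ and $\cP$ are $G$-algebras. For an integer $n\ge2$, evaluation at $n$ maps $\cB$ to $\lK(X^{\hot n})$. Regarding $X^{\hot n}$ as ungraded, we obtain a class $\mathrm{ev}_n\in KK^G(\cB,E^{\otimes n})$.

\begin{proposition}\label{prop-limit}
The following hold in both cases.
\begin{itemize}
\item[(i)] The algebra $\cP$ is nuclear.
\item[(ii)] There is an equivariant unital $*$-homomorphism from $C(Q(\cC))$ to the centre of $M(\cP)$ that sends $\hat c$ to $\overline c$. If $Y\subset Q(\cC)$ is open and contains all states, then $[C_0(Y)\cP]=\cP$.
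\item[(iii)] There is $\beta\in KK^G(\C,\cB)$ with $\beta\otimes_\cB\mathrm{ev}_n=x^{\otimes n}$ for all $n\ge2$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\cJ$ be the ideal of those $a\in\lL(\cE)$ with $\|a_t\|\to0$ as $t\to\infty$, and write $\equiv$ for equality modulo $\cJ$. The elements of $\cB$ are compact over compact subsets of $T$, so $\cB\cap\cJ=\cI$. Thus $\cP$ is the ideal generated by $w=r^*r$ in $\cM_\infty=\cM/(\cM\cap\cJ)$.

\medskip
(i) Let $c,c'\in\lL(X)$ be even and $b\in\cV$. By Lemma \ref{lem-est}(ii), the commutators of $\overline c_t$ with $\overline{c'}_t$, $\wt b_t$ and $r_t$ have norm $O(t^{-1/2})$. Also $\overline c$ commutes with $\varepsilon$. Hence
\begin{equation}\label{eq-central}
[\overline c,a]\equiv0\qquad\text{for all even }c\in\lL(X)\text{ and all }a\in\cM.
\end{equation}

In the next formulas, an element of $\cV$ under a bar stands for its fibre at $1$ if we are in the continuous case. Odd operators on different factors anticommute, and a single factor contributes $O(1/t)$ to an average. Therefore
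\[
\{\wt b,\wt{b'}\}\equiv\overline{\{b,b'\}}\qquad(b,b'\in\cV).
\]
Next let $b=hb'h$, where $b'\in\cV$ and $h$ is $(1+D^2)^{-1}$, respectively $(1+D'^2)^{-1}$. Such elements are dense in $\cV$. They preserve the domain of $D$, respectively $D'$, and have a bounded anticommutator with it. So $\wt b$ preserves $\dom\wt D$, and $\{\wt D,\wt b\}$ is bounded with $\{\wt D,\wt b\}\equiv\overline{\{D,b\}}$. We have
\begin{align*}
\{u,\wt b\}-i[w,\wt b]&=r\wt b+\wt br^*=r\{\wt D,\wt b\}r^*,\\
\{u,\wt b\}+i[w,\wt b]&=r^*\wt b+\wt br=r^*\{\wt D,\wt b\}r.
\end{align*}
By \eqref{eq-central}, both right-hand sides are congruent to $\overline{\{D,b\}}\,w$. So $[w,\wt b]\equiv0$ and $\{u,\wt b\}\equiv\overline{\{D,b\}}\,w$. By density, $w$ is central in $\cM_\infty$, and then so is $\{u,\wt b\}$ for every $b\in\cV$. Finally, $u^2=w-w^2$ and $\varepsilon^2=1$, and $\varepsilon$ anticommutes with $u$ and all $\wt b$.

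We have shown that $\cM_\infty$ is generated by its centre and by the self-adjoint elements $\varepsilon,u,\wt b$, all of whose anticommutators are central. The centre and any $m$ of these elements generate a subalgebra whose image in each irreducible representation is spanned by $2^m$ ordered monomials. So $\cM_\infty$ is an inductive limit of subhomogeneous algebras. Hence it is nuclear, and so is its ideal $\cP$.

\medskip
(ii) By \eqref{eq-central}, $c\mapsto\overline c$ is an equivariant positive linear contraction from $\cC$ to the centre of $\cM_\infty$. Composition with it is an equivariant continuous map from the spectrum of this centre to $Q(\cC)$. This gives the homomorphism.

Let $e$ run through an approximate unit of $\cC$. Then $e\to1$ strictly in $\lL(X)$. As $D$ has compact resolvent,
\[
\delta(e):=\|(1+D^2)^{-1/2}(1-e)(1+D^2)^{-1/2}\|\longrightarrow0.
\]
Lemma \ref{lem-est}(iii) gives $r^*(1-\overline e)r\le2\delta(e)$. In an irreducible representation of $\cP$, the algebra $C(Q(\cC))$ acts by evaluation at a point $\rho$, and $w$ acts by a scalar $\omega$. We have $\omega>0$, because $w$ generates $\cP$ as an ideal. Now $\omega(1-\rho(e))\le2\delta(e)$, so $\rho$ is a state and lies in $Y$. Thus no irreducible representation of $\cP$ vanishes on the ideal $[C_0(Y)\cP]$.

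\medskip
(iii) The closed right ideal $[w\cB]$ contains $\cI$, because $w$ has dense range. It maps onto $[w\cP]=\cP$, so it equals $\cB$. Hence the functional calculus $C_0(\mathbb R)\to\cB$ of $\wt D$ is nondegenerate. It follows that $F=\frac2\pi\arctan\wt D$ is a multiplier of $\cB$ with $1-F^2\in\cB$. By \eqref{eq-arctan} and \eqref{eq-gD}, $g(F)-F$ is an integral over $[1,\infty)$ of elements of $\cB$ of norm at most $2\|b_g\|\lambda^{-2}$. So it lies in $\cB$, and $F$ is $G$-continuous.

Grade the Hilbert $\cB$-module $\cB$ by left multiplication with $\varepsilon$, and let $\beta$ be the class of the cycle $(\cB,F)$. Its product with $\mathrm{ev}_n$ is the class of $(X^{\hot n},\wt D_n)$, which is $x^{\otimes n}$.
\end{proof}

\subsection{Case of an arbitrary class}
In this subsection we use the discrete case.

\begin{proposition}\label{prop-nil}
Let $x\in KK^G(\C,E)$ be carried by $H\otimes E$, where $H$ is mixing, and let $A$ be a $G$-algebra.
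\begin{itemize}
\item[(i)] If $a\in\Ktop_*(G;A)$ and $\mu(a)=0$, then $x^{\otimes n}\cdot a=0$ for all large $n$.
\item[(ii)] If $y\in K_*(A\rtimes G)$, then $x^{\otimes n}\cdot y$ lies in the image of the assembly map for $A\otimes E^{\otimes n}$ for all large $n$.
\end{itemize}
\end{proposition}
\begin{proof}
Choose $D$ by Lemma \ref{lem-unbounded}, and let $\cC$ be the algebra of even compact operators on $H$. By Lemma \ref{lem-Y} and Proposition \ref{prop-limit}, $\cP$ is proper and nuclear. So
\[
0\to A\otimes\cI\to A\otimes\cB\to A\otimes\cP\to0
\]
is exact, and its quotient is proper. The quotient of $(A\otimes\cB)\rtimes G$ by $(A\otimes\cI)\rtimes G$ lies between the full and the reduced crossed products of $A\otimes\cP$. By (F2), we conclude:
\begin{equation}\label{eq-hyp}
\text{the sequence remains exact under $\rtimes\,G$, and $\mu$ is bijective for $A\otimes\cP$.}
\end{equation}
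This is the only place where mixing is used.

Let $\Phi$ be either of the functors $\Ktop_*(G;A\otimes-)$ and $K_*((A\otimes-)\rtimes G)$. By (F1), the composite
\[
\Phi(\cI)\longrightarrow\Phi(\cB)\xrightarrow{(\mathrm{ev}_n)}\prod_n\Phi(E^{\otimes n})
\]
is injective with image $\bigoplus_n\Phi(E^{\otimes n})$. So the six-term sequence reduces to a short exact sequence $0\to\Phi(\cI)\to\Phi(\cB)\to\Phi(\cP)\to0$. By \eqref{eq-hyp} and the snake lemma, the inclusion $\cI\subset\cB$ induces isomorphisms between the kernels of the two assembly maps, and between their cokernels. Hence each element of the kernel or the cokernel for $A\otimes\cB$ is killed by all but finitely many $\mathrm{ev}_n$. Apply this to $\beta\cdot a$ and $\beta\cdot y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Multiples of a mixing representation are mixing. So by Lemmas \ref{lem-V} and \ref{lem-move}, $x$ is carried by a mixing representation. The first assertion is now Proposition \ref{prop-nil} with $E=\C$.

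Suppose that $x$ is invertible over all compact subgroups. By (F3) it acts invertibly on $\Ktop_*(G;A)$. Hence $\mu$ is injective, and its image has zero intersection with the subgroup $L$ of elements killed by a power of $x$. For $y\in K_*(A\rtimes G)$, we can write $x^n\cdot y=\mu(x^n\cdot a)$ for some $n$ and $a$. Then $y-\mu(a)\in L$. So $L$ is a complement of the image of $\mu$.
\end{proof}

\subsection{Case of the unit class}
In the continuous case the ideal $\cI$ is contractible up to Morita equivalence. To use this in $KK^G$, we need an equivariant section.

\begin{lemma}\label{lem-split}
In the continuous case, suppose that $H=L^2(G)\otimes H_0$ for a graded Hilbert space $H_0$ with the trivial action. Let $\cC=C_0(G)$ act by multiplication. Then $\cP$ is proper, and the quotient map $q:\cB\to\cP$ has an equivariant completely positive contractive section.
\end{lemma}
\begin{proof}
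Put $Y=Y(\cC)$. By Lemma \ref{lem-Y} and Proposition \ref{prop-limit}(ii), $\cP$ is proper over $Y$. The operators $\overline c$ with $c\in\cC$ now commute exactly. So $\hat c\mapsto\overline c$ defines an equivariant unital $*$-homomorphism $\theta:C(Q(\cC))\to\cM$ that lifts the action on $\cP$.

Let $e$ run through an approximate unit of $\cC$. Then $(4\hat e-3)_+\in C_0(Y)$, and its image $(4\overline e-3)_+$ tends to $1$ strictly in $\lL(\cE)$. Thus $C_0(Y)$ acts nondegenerately on $\cI$ and on $\cP$, hence on $\cB$. Therefore $\theta$ extends equivariantly to $C_b(Y)\to M(\cB)$.

As $\cP$ is nuclear, the Choi--Effros theorem gives a completely positive contractive section $\sigma_0$ of $q$. Take $k$ and $\chi$ as in \eqref{eq-cutoff}. For $a$ in the dense ideal $C_c(Y)\cP$, define
\[
\sigma(a)=\int_Gg\Bigl(\theta(k)\,\sigma_0\bigl(\chi\,g^{-1}(a)\bigr)\,\theta(k)\Bigr)\,dg.
\]
The integrand is norm continuous. It has compact support, because the action on $Y$ is proper and the support of $\chi$ meets $G$-compact sets in compact sets. So $\sigma(a)\in\cB$. The map $\sigma$ is completely positive, and it is equivariant by left invariance of the Haar measure. If $0\le a\le1$, the integrand is dominated by $\theta(g(k)^2)$, so $0\le\sigma(a)\le1$. Hence $\sigma$ extends to a completely positive contraction on $\cP$. Finally, functions on $Y$ act centrally on $\cP$, so
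\[
q(\sigma(a))=\int_Gg(k^2\chi)\,a\,dg=a.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Assume (i). By Lemmas \ref{lem-V} and \ref{lem-move}, the unit of $R(G)$ is carried by a representation $H=L^2(G)\otimes H_0$ as in Lemma \ref{lem-split}. So there is a homotopy from the unit cycle $(\C,0)$ to a cycle on $H$. Lemma \ref{lem-unbounded}, applied over $C[0,1]$, turns it into an unbounded cycle $(X',D')$. With $D=D'_1$ and $\cC=C_0(G)$, we are in the continuous case of \S\ref{ss-limit}.

The algebra $\cP$ is separable, nuclear and proper. The ideal $\cI=\lK(\cE)$ is equivariantly Morita equivalent to $C_0[2,\infty)$ with the trivial action, so it is zero in $KK^G$. By Lemma \ref{lem-split} and (F4), $q$ is invertible in $KK^G$. Put
\[
\eta=\beta\otimes_\cB q,\qquad d=q^{-1}\otimes_\cB\mathrm{ev}_2.
\]
By Proposition \ref{prop-limit}(iii), $\eta\otimes_\cP d=\beta\otimes_\cB\mathrm{ev}_2=x^2=1$. This proves (ii).

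Conversely, assume (ii), with $\cP$ proper over $Y$. The Hilbert space $H$ of the product $\eta\otimes_\cP d$ has a nondegenerate covariant representation of $C_0(Y)$. The map $\xi\mapsto(g\mapsto k\,g^{-1}\xi)$ embeds $H$ isometrically and equivariantly into $L^2(G,H)$ with the translation action. So $H$ is tempered, which proves (i).

Finally, (ii) makes every $G$-algebra $A$ a retract in $KK^G$ of the proper algebra $A\otimes\cP$. By (F1) and (F2), both assembly maps for $A$ are bijective.
\end{proof}

\section{Consequences for discrete groups}

In this section $\Gamma$ is a countable group. Let $\CI$ be the localizing subcategory of $KK^\Gamma$ generated by the algebras induced from finite subgroups. We recall some of its properties from Meyer and Nest \cite{MN}. It contains all proper algebras. It is closed under retracts and under tensor products with arbitrary $\Gamma$-algebras, and it is preserved by induction from subgroups. If it contains $\C$, then $\Cs(\Gamma)\to\Cs_\red(\Gamma)$ is a $KK$-equivalence and both algebras satisfy the UCT. Together with Theorem \ref{thmA}, this gives
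\begin{equation}\label{eq-CI}
\Gamma\text{ is $K$-amenable}\iff\C\in\CI\iff\CI=KK^\Gamma.
\end{equation}

\begin{proof}[Proof of Corollary \ref{corB}]
The UCT follows from \eqref{eq-CI}. The Novikov conjecture and the assertion on projections are the standard consequences of the Baum--Connes conjecture \cite{BCH}.

Let $\Lambda\subset\Gamma$ be a normal subgroup such that $\Lambda$ and $\Gamma/\Lambda$ are $K$-amenable. Suppose first that $\Lambda$ has finite index $m$. Then $\Gamma$ embeds into $\Lambda^m\rtimes S_m$. Take the unbounded homotopy $(X',D')$ for $\Lambda$ from the proof of Theorem \ref{thmA}. Its $m$-th graded tensor power over $C[0,1]$, with the operator $\sum_j(D')^{(j)}$, is a homotopy for $\Lambda^m\rtimes S_m$, where $S_m$ acts by graded permutations. It starts at the unit cycle. It ends on a representation whose restriction to the finite index subgroup $\Lambda^m$ is a multiple of the regular one, and such a representation is tempered. Hence $\Lambda^m\rtimes S_m$ and its subgroup $\Gamma$ are $K$-amenable.

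In general, inflation from $\Gamma/\Lambda$ to $\Gamma$ preserves triangles and countable direct sums. By \eqref{eq-CI} for $\Gamma/\Lambda$, the $\Gamma$-algebra $\C$ therefore lies in the localizing subcategory generated by algebras induced from preimages of finite subgroups of $\Gamma/\Lambda$. We have just seen that these preimages are $K$-amenable. By \eqref{eq-CI}, all algebras induced from them lie in $\CI$. Thus $\C\in\CI$, and $\Gamma$ is $K$-amenable.
\end{proof}

Recall that a separable $\Cs$-algebra $B$ is \emph{$K$-nuclear} if the unit of $KK(B,B)$ is represented on a nuclear correspondence \cite{Skandalis}. This property is invariant under $KK$-equivalence, so the UCT implies it.

\begin{proof}[Proof of Corollary \ref{corD}]
Let $B=\Cs_\red(\Gamma)$ with the trivial action, and let $\tau$ be its canonical trace. Let $x\in KK^\Gamma(\C,B)$ be the class of the module $B$, on which $g$ acts by left multiplication with $\lambda_g$. It is the image of the unit of $KK(B,B)$ under restriction to $\Gamma$. So $x$ is carried by a nuclear correspondence $X$, which we may assume to be unital.

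The correspondence $Z=X\otimes\ell^2$ is also nuclear; let $\pi$ be its left action. By \cite[Th\'eor\`eme 1.5]{Skandalis}, there is an adjointable isometry $V:Z\to\ell^2(\Gamma)\otimes\ell^2\otimes B$ such that $V^*(\lambda_g\otimes1)V-\pi(\lambda_g)$ is compact for every $g$. By \eqref{eq-V} and Lemma \ref{lem-move}, Proposition \ref{prop-nil} applies to $x$. Let $\Delta_n:B\to B^{\otimes n}$ be the homomorphism $\lambda_g\mapsto\lambda_g^{\otimes n}$. It satisfies $\tau^{\otimes n}\circ\Delta_n=\tau$, and $x^{\otimes n}\cdot y=(\Delta_{n+1})_*(y)$ for $y\in K_*(B)$.

Since $\Gamma$ is torsion-free, $\Ktop_*(\Gamma;B^{\otimes n})$ is the limit of the groups $KK_*(C(L),B^{\otimes n})$ over the finite subcomplexes $L\subset B\Gamma$. Let $a\in K_*(L)$ with $\mu(a)=0$. By Proposition \ref{prop-nil}(i), after enlarging $L$ we have $x^{\otimes n}\cdot a=0$ in $KK_*(C(L),B^{\otimes n})$ for some $n$. This element is $a$ twisted by the flat bundle with holonomy $g\mapsto\lambda_g^{\otimes n}$. So its pairing with a class $v\in K^*(L)$ of the same parity is $(\Delta_n)_*\mu(v\cap a)$. Applying $\tau^{\otimes n}$ and Atiyah's $L^2$-index theorem \cite{Atiyah}, we get $\langle v,a\rangle=0$ for all $v$. Hence $a$ is torsion.

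Now let $\Gamma$ embed coarsely into a Hilbert space. Then it has a $\gamma$-element \cite{Tu-gamma}. For all coefficients, $\gamma$ acts on the $K$-theory of the reduced crossed product as an idempotent whose range is the image of $\mu$. For a projection $p\in B$, put $y=(1-\gamma)\cdot[p]$. For large $n$, the class $x^{\otimes n}\cdot y$ is fixed by $\gamma$ by Proposition \ref{prop-nil}(ii). It is also killed by $\gamma$, so it is zero. Thus $\tau(y)=\tau^{\otimes(n+1)}((\Delta_{n+1})_*y)=0$. Hence $\tau(p)=\tau(\gamma\cdot[p])$, which is an integer by \cite{Atiyah}. As $\tau$ is faithful, $p$ is $0$ or $1$.
\end{proof}

The construction is also useful when the representation is not mixing. We end with a permanence property obtained in this way.

\begin{corollary}
Let $\Gamma$ be an exact countable group that acts on a countable set $S$ with an invariant mean. Suppose that the stabilizer of every nonempty finite subset of $S$ satisfies the Baum--Connes conjecture with coefficients. Then so does $\Gamma$.
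\end{corollary}
\begin{proof}
The trivial representation is weakly contained in $\ell^2(S)$. By Lemmas \ref{lem-V} and \ref{lem-move}, $x=1$ is carried by a multiple of $\ell^2(S)$. Apply the discrete case of \S\ref{ss-limit} with $\cC=c_0(S)$. By the proof of Proposition \ref{prop-nil}, it suffices to check \eqref{eq-hyp} for reduced crossed products. Its first half holds because $\Gamma$ is exact.

Let $\rho$ be a probability measure on $S$, and let $F$ be the finite set where it attains its maximum. Choose $\delta>0$ with $F=\{\rho>\delta\}=\{\rho\ge\delta\}$, and a finite set $F'\supset F$ with $\rho(F')>1-\delta$. The set
\[
\{\nu\in Q(\cC):\nu>\delta\text{ on }F,\ \nu<\delta\text{ on }F'\setminus F,\ \nu(F')>1-\delta\}
\]
is an open neighbourhood of $\rho$, and each of its points satisfies $\{\nu>\delta\}=F$. So the union of its translates maps continuously and equivariantly to the orbit of $F$.

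Countably many such invariant open sets cover the states. By Proposition \ref{prop-limit}(ii), $A\otimes\cP$ is then the closure of an increasing sequence of invariant ideals, starting from $0$, whose successive quotients are induced from stabilizers of nonempty finite sets. Bijectivity of $\mu$ is preserved by induction \cite{CE} and by increasing unions of ideals. Since $\Gamma$ is exact, it is also preserved by extensions \cite{CE}. This proves the second half of \eqref{eq-hyp}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arveson} W.~Arveson, \emph{Notes on extensions of $\Cs$-algebras}, Duke Math. J. \textbf{44} (1977), 329--355.

\bibitem{Atiyah} M.~F.~Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque \textbf{32--33} (1976), 43--72.

\bibitem{BJ} S.~Baaj and P.~Julg, \emph{Th\'eorie bivariante de Kasparov et op\'erateurs non born\'es dans les $\Cs$-modules hilbertiens}, C. R. Acad. Sci. Paris S\'er. I \textbf{296} (1983), 875--878.

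\bibitem{BCH} P.~Baum, A.~Connes and N.~Higson, \emph{Classifying space for proper actions and $K$-theory of group $\Cs$-algebras}, Contemp. Math. \textbf{167} (1994), 240--291.

\bibitem{CE} J.~Chabert and S.~Echterhoff, \emph{Permanence properties of the Baum--Connes conjecture}, Doc. Math. \textbf{6} (2001), 127--183.

\bibitem{CEM} J.~Chabert, S.~Echterhoff and R.~Meyer, \emph{Deux remarques sur l'application de Baum--Connes}, C. R. Acad. Sci. Paris S\'er. I \textbf{332} (2001), 607--610.

\bibitem{Cuntz} J.~Cuntz, \emph{$K$-theoretic amenability for discrete groups}, J. Reine Angew. Math. \textbf{344} (1983), 180--195.

\bibitem{FG} P.~Fima and E.~Germain, \emph{The $KK$-theory of amalgamated free products}, arXiv:1510.02418.

\bibitem{Hasegawa} K.~Hasegawa, \emph{$KK$-equivalence for amalgamated free product $\Cs$-algebras}, arXiv:1510.02061.

\bibitem{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001), 23--74.

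\bibitem{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem{Hudson} R.~L.~Hudson, \emph{A quantum-mechanical central limit theorem for anti-commuting observables}, J. Appl. Probability \textbf{10} (1973), 502--509.

\bibitem{JV} P.~Julg and A.~Valette, \emph{$K$-theoretic amenability for $SL_2(\mathbb Q_p)$, and the action on the associated tree}, J. Funct. Anal. \textbf{58} (1984), 194--215.

\bibitem{Kasparov} G.~Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. \textbf{91} (1988), 147--201.

\bibitem{KS} G.~Kasparov and G.~Skandalis, \emph{Groups acting properly on ``bolic'' spaces and the Novikov conjecture}, Ann. of Math. \textbf{158} (2003), 165--206.

\bibitem{MN} R.~Meyer and R.~Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259.

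\bibitem{Nishikawa} S.~Nishikawa, \emph{Direct splitting method for the Baum--Connes conjecture}, J. Funct. Anal. \textbf{277} (2019).

\bibitem{OpenAI} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity} and \emph{A torsion-free counterexample to the Kadison--Kaplansky projection conjecture}, preprints (2026), github.com/openai/math.

\bibitem{Pimsner} M.~Pimsner, \emph{$KK$-groups of crossed products by groups acting on trees}, Invent. Math. \textbf{86} (1986), 603--634.

\bibitem{RW} G.~A.~Raggio and R.~F.~Werner, \emph{Quantum statistical mechanics of general mean field systems}, Helv. Phys. Acta \textbf{62} (1989), 980--1003.

\bibitem{Skandalis} G.~Skandalis, \emph{Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J.~Cuntz)}, $K$-Theory \textbf{1} (1988), 549--573.

\bibitem{Thomsen} K.~Thomsen, \emph{On the $KK$-theory and the $E$-theory of amalgamated free products of $\Cs$-algebras}, J. Funct. Anal. \textbf{201} (2003), 30--56.

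\bibitem{Tu} J.-L.~Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory \textbf{17} (1999), 215--264.

\bibitem{Tu-gamma} J.-L.~Tu, \emph{The gamma element for groups which admit a uniform embedding into Hilbert space}, Oper. Theory Adv. Appl. \textbf{153} (2005), 271--286.

\end{thebibliography}
\end{document}
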